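\documentclass[11pt]{article}

\usepackage[margin=1.12in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bk}{\backslash}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ee}{\mathrm e}
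\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}

\title{The global sup-norm of cusp forms on $\GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Y=\PGL_n(\Z)\bk\PGL_n(\R)/\mathrm{PO}(n)$, and put
$c(n)=n(n-1)(n-2)/12$ and $m=\lfloor n/2\rfloor$. We study the supremum,
over all of $Y$, of an $L^2$-normalized Hecke cusp form with regular
parameter of size $T$. For Maass forms and $n\geq20$ we prove that it equals,
up to constants, the supremum of the first Whittaker coefficient. For
$n\geq6$, apart from a factor $L(1,\Ad)^{-1/2}$, its exponent lies between
$c(n)+m/6$ and $c(n)+m/2$. For cohomological forms and $n\geq4$ we find its
exact order, $T^{c(n)+m/4}L(1,\Ad)^{-1/2}$. In particular, the
$(n-1)$st symmetric power of a holomorphic eigenform of weight $k$ has
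sup-norm $k^{c(n)+m/4+o(1)}$, unconditionally.
\end{abstract}

\section{Introduction}

Let $G=\PGL_n(\R)$, $K=\mathrm{PO}(n)$ and $\Gamma=\PGL_n(\Z)$. Let $X=G/K$
and $Y=\Gamma\bk X$, and give $\Gamma\bk G$ total measure one. Write
\[
 r:=n-1,\qquad q:=\dim X-r=\frac{n(n-1)}2,\qquad
 m:=\Big\lfloor\frac n2\Big\rfloor,\qquad
 c(n):=\frac{n(n-1)(n-2)}{12}.
\]
Let $\pi\subset L^2(\Gamma\bk G)$ be the space of level one vectors in a
cuspidal automorphic representation of $\PGL_n$ over $\mathbb Q$. Let
$\lambda\in\C^n$ be its infinitesimal character, and put $T=\norm\lambda$
and $L_\pi=L(1,\pi,\Ad)$, the finite part of the adjoint $L$-value. We
assume that $T$ is large and that $\pi$ is \emph{uniformly regular}:
$\abs{\lambda_i-\lambda_j}\geq\kappa T$ for $i\ne j$, with $\kappa>0$ fixed.
We consider two kinds of $\pi$.
\begin{enumerate}[leftmargin=2.6em]
\item[(M)] \emph{Maass type.} Here $\pi$ is spherical and tempered, and $V$
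is its line of $K$-fixed vectors.
\item[(C)] \emph{Cohomological type.} Here $\pi$ is unitarily induced from
discrete series of $\GL_2(\R)$ of weights $\ell_1>\dots>\ell_m$, trivial on
positive scalars, together with a sign character if $n$ is odd. The space
$V$ is the minimal $K$-type, of highest weight $(\ell_1,\dots,\ell_m)$.
\end{enumerate}
Let $v_1,\dots,v_d$ be an orthonormal basis of $V$, and let $W_v$ be the
first Whittaker coefficient of $v$, defined in \eqref{eq:W}. Put
\[
 \abs\Phi^2=\frac1d\sum_{i=1}^d\abs{v_i}^2,\qquad
 \abs W^2=\frac1d\sum_{i=1}^d\abs{W_{v_i}}^2.
\]
Thus $\abs\Phi$ is a function on $Y$ with $L^2$-norm one. In case (M) we
have $\abs\Phi=\abs\phi$ for a Hecke--Maass cusp form $\phi$.

Sarnak \cite{Sar} showed that $\phi\ll T^{q/2}$ on compact subsets of $Y$.
Near the cusp the forms are much larger. Our first theorem shows that a
single Fourier coefficient accounts for their full size.

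\begin{theorem}[Maass forms]\label{thm:M}
Let $\pi$ be of type \textup{(M)}. If $n\geq20$, then
\begin{equation}\label{eq:equiv}
 \norm\phi_{L^\infty(Y)}\asymp\norm W_\infty.
\end{equation}
If $n\geq6$, then
\begin{equation}\label{eq:M}
 T^{c(n)+m/6}\ll L_\pi^{1/2}\norm\phi_{L^\infty(Y)}\ll T^{c(n)+m/2+\eps}.
\end{equation}
The lower bound holds for every $n\geq2$.
\end{theorem}

The function $\abs W$ is a constant multiple of $L_\pi^{-1/2}$ times the
modulus of a special function depending only on $\lambda$. So
\eqref{eq:equiv} determines the order of magnitude of each individual form
from $\lambda$ and $L_\pi$. For cohomological forms we can also evaluate the
special function.

\begin{theorem}[Exact order]\label{thm:C}
Let $n\geq4$ and let $\pi$ be of type \textup{(C)}. Then
\begin{equation}\label{eq:C}
 \norm\Phi_{L^\infty(Y)}\asymp\norm W_\infty
 \asymp T^{c(n)+m/4}L_\pi^{-1/2}.
\end{equation}
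In particular, if $\pi=\Sym^{n-1}f$ for a holomorphic Hecke eigenform $f$ of
level one and weight $k$, then
$\norm\Phi_{L^\infty(Y)}=k^{c(n)+m/4+o(1)}$.
\end{theorem}

For most Maass forms the $L$-value can be removed as well.

\begin{corollary}[Almost all Maass forms]\label{cor}
Let $n\geq6$ and let $\kappa$ be small. Among the $\pi$ of type \textup{(M)}
with $T_0\leq T\leq2T_0$, all but a proportion $O(T_0^{-\eps})$ satisfy
$T^{c(n)+m/6-\eps}\ll\norm\phi_{L^\infty(Y)}\ll T^{c(n)+m/2+\eps}$.
\end{corollary}

Both theorems rest on Proposition~\ref{prop:reduction}, which bounds $\Phi$
by $W$ on the whole of $Y$ with an error of smaller order.

\subsection{The sup-norm problem}

Most work on the problem concerns a fixed compact set. There Hecke
amplification saves a power of $T$, as shown by Iwaniec--Sarnak \cite{IS}
for $n=2$, and by Blomer--Maga \cite{BM} and Marshall \cite{Mar} in higher
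rank. Blomer--Harcos--Maga--Mili\'cevi\'c \cite{BHMM} recently obtained
power savings for minimal $K$-types on $\GL(n)$. Without Hecke operators,
Lutsko \cite{Lut} proved $o(T^{q/2})$ locally on every locally symmetric
space, and saved $(\log T)^{r/2}$ when the injectivity radius is bounded
below. In a real hyperbolic cusp his argument reaches the heights $T^\beta$,
$\beta<1/2$, and he identifies the Airy transition at height $T$ as the
obstacle to a global statement. The present paper is about this transition
region.

Brumley--Templier \cite{BT} discovered that in higher rank the transition
destroys Sarnak's bound. They proved $\norm\phi_\infty\gg T^{c(n)-\eps}$,
and improved the exponent to $3/4$ for self-dual parameters when $n=3$.
Blomer--Harcos--Maga \cite{BHM} gave the upper bound
$T^{(n^2-2)(n+1)/8+\eps}$. These exponents grow like $n^3/12$ and $n^3/8$.
Felber--T\'oth \cite{FT} have since bounded the spherical Whittaker function
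itself by $T^{c(n)+O(n)}$. Theorem~\ref{thm:M} and Corollary~\ref{cor} give
that exponent for the cusp form, and raise the lower bound of \cite{BT} by
$T^{m/6}$.

Sharp results are rare. The model for Theorem~\ref{thm:C} is the theorem of
Xia \cite{Xia} that a holomorphic Hecke eigenform of weight $k$ has sup-norm
$k^{1/4+o(1)}$. This is the case $n=2$ of our formula. For Maass forms on
the modular surface, \eqref{eq:equiv} would give the exponent $1/6$, far
below the exponent $5/12$ of \cite{IS}.

\begin{remark}
Two of our lemmas apply more widely. Lemmas~\ref{lem:local} and
\ref{lem:average} show that \emph{every} normalized cuspidal Laplace
eigenfunction on $Y$ with eigenvalue at most $T^2$ is
$O(T^{(n-1)(n^2+n+6)/12+\eps})$. This needs neither regularity nor Hecke
operators, and improves the exponent of \cite{BHM} quoted above. In case
(C), Lemma~\ref{lem:local} alone gives $\abs\Phi\ll T^{(q+r)/4}$ on compact
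sets. For $n=3$ this reads $\ell_1^{7/4}$ in the normalization of
\cite{BHMM}, which omits our factor $1/d$; their Theorem~2 has exponent
$2-1/14$.
\end{remark}

\subsection{Proof plan and the Rankin--Selberg viewpoint}

The full Whittaker expansion on $\GL(n)$ has too many terms to be estimated
by absolute values. We use it only high in the cusp, where $\Phi$ is almost
invariant under the commutator subgroup of the unipotent radical. Only the
abelian terms survive there, and their coefficients are absolutely summable
once $n\geq4$.

Everywhere else we use no Fourier expansion. A mean value inequality bounds
$\abs\Phi^2$ by its mass nearby, multiplied by the number of times a small
ball wraps around the cusp. The Rankin--Selberg integral shows that this
mass is small. It loses a power of $T$ linear in $n$, but leaving the
abelian region gains such a power too. A convexity argument compares the
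two.

It remains to find the size of $W$. Brumley--Templier showed that the
spherical Whittaker function is governed by the Jacobi matrices with a given
spectrum. We observe that the one which is symmetric about both diagonals
always produces a caustic of corank $m$, and that no larger corank occurs.
In case (C) the relevant matrices are antisymmetric and there are no
caustics, which is why the answer is exact. Our use of localized vectors
follows the orbit method of Nelson--Venkatesh \cite{NV}, though all
estimates are proved directly.

Section~\ref{s:prelim} collects the preliminaries. Section~\ref{s:W}
estimates $W$, Section~\ref{s:cusp} compares $\Phi$ with $W$, and
Section~\ref{s:proof} proves the theorems and describes what is left open.

\section{Notation and preliminaries}\label{s:prelim}

Implied constants may depend on $n$ and $\kappa$, and on the parameters
$\eps,A,j$ when these occur. We write $\mathfrak g=\mathfrak k\oplus
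\mathfrak p$ for the decomposition into antisymmetric and symmetric
matrices, and embed $\GL_{n-1}(\R)$ in the upper left corner of $G$.

\subsection{Coordinates and orbit geometry}

Let $N$ be the upper unipotent group and $\Gamma_N=\Gamma\cap N$. For
$y\in\R_{>0}^r$ put
$a(y)=\diag(y_1\cdots y_r,\,y_2\cdots y_r,\dots,y_r,1)$. A positive root is
a pair $\alpha=(i,j)$ with $i<j$. It has height $\hgt\alpha=j-i$ and root
vector $E_\alpha=E_{ij}$, and we put $y^\alpha=y_i\cdots y_{j-1}$. Define
\[
 \delta(y)=\prod_\alpha y^\alpha=\prod_iy_i^{i(n-i)},\qquad
 D(y)=\prod_iy_i^{i},\qquad D^*(y)=\prod_iy_i^{n-i}.
\]
At $y=(T,\dots,T)$ we have $D=D^*=T^q$ and $\delta/D=T^{2c(n)}$. Call
$g=xa(y)$, $x\in N$, \emph{reduced} if every $y_i\geq\sqrt3/2$. Each point
of $Y$ has a reduced representative.

\begin{lemma}[Orbit count]\label{lem:count}
If $g=xa(y)$ is reduced and $0<\eta\leq1$, then
\[
 \#\{\gamma\in\Gamma:d_X(gK,\gamma gK)\leq2\eta\}
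 \ll\prod_\alpha(1+\eta y^\alpha).
\]
\end{lemma}

\begin{proof}
Such a $\gamma g$ lies in $Na(y')K$ with $y_i'\asymp y_i$. By the Siegel
property, $\gamma$ lies in boundedly many cosets in $\Gamma_N\bk\Gamma$. Two
elements of one coset differ by some $\gamma_0\in\Gamma_N$ with
$d_X(gK,\gamma_0gK)\leq4\eta$. The $\alpha$-entry of $x^{-1}\gamma_0x$ is
then $O(\eta y^\alpha)$. It equals the $\alpha$-entry of $\gamma_0$ plus a
function of $x$ and of the entries of smaller height. Now choose the entries
in order of height.
\end{proof}

\subsection{Derivatives of the minimal \texorpdfstring{$K$}{K}-type}

Put $\sigma=1$ in case (M) and $\sigma=1/2$ in case (C). Let
$\Delta=\sum X_a^2$, summed over an orthonormal basis of $\mathfrak p$ for
the trace form. Comparing the Casimir elements of $G$ and $K$ shows that, on
a $K$-type of highest weight $\ell'$,
\[
 -\Delta=\tfrac12\norm{\ell'}^2-\sum_i\lambda_i^2+O(1+\norm{\ell'}).
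\]
In case (C), $\sum\lambda_i^2=\frac12\sum(\ell_i-1)^2$. Hence in both cases
$-\Delta=O(T^{2\sigma})$ on all $K$-types within bounded distance of $V$.
Since $\sum\norm{X_aw}^2=\langle-\Delta w,w\rangle$, induction gives
\begin{equation}\label{eq:words}
 \norm{uv}\ll T^{\sigma j_1+j_2}\norm v\qquad(v\in V)
\end{equation}
for each word $u$ with $j_1$ letters in $\mathfrak p$ and $j_2$ letters in
$\mathfrak k$.

Fix a basis $Y_b$ of $\mathfrak k$. For $0<\eta\leq1$ let $S_{j,\eta}(w)$ be
the sum of $\norm{uw}$ over the words $u$ of length at most $j$ in the
letters $\eta X_a$ and $\eta^2Y_b$, and let $S_j=S_{j,1}$. For a unit vector
$v\in V$ we have $S_j(v)\ll T^j$. In case (C) we also have
$S_{j,T^{-1/2}}(v)\ll1$, and Weyl's dimension formula gives
\begin{equation}\label{eq:dim}
 d\asymp T^{(q-m)/2}.
\end{equation}

\subsection{Rankin--Selberg theory}

For smooth $w\in\pi$ put
\begin{equation}\label{eq:W}
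 W_w(g)=\int_{\Gamma_N\bk N}w(xg)\,\ee^{-2\pi\ii\sum x_{i,i+1}}\dd x.
\end{equation}
Then $\norm W_\infty\leq\norm\Phi_\infty$. Also
\begin{equation}\label{eq:equivariance}
 W_{E_{ij}w}(a(y))=
 \begin{cases}2\pi\ii y_i\,W_w(a(y))&(j=i+1),\\0&(j>i+1).\end{cases}
\end{equation}
We use three standard facts; see \cite{JS,Gol} and \cite[Section~4]{LaM}.

First, for a normalization of the measure depending only on $n$,
\begin{equation}\label{eq:kirillov}
 \int_{N_{n-1}\bk\GL_{n-1}(\R)}\abs{W_w(h)}^2\dd h=\frac{\norm w^2}{L_\pi}.
\end{equation}
In Iwasawa coordinates $\dd h=(D/\delta)\dd^\times y\dd k$. Therefore
\[
 \dd\nu=L_\pi\abs{W(a(y))}^2\frac{D(y)}{\delta(y)}\dd^\times y
\]
is a probability measure.

Second, extend $D$ to $G$ by $D(xa(y)k)=D(y)$, and let
$E(g,s)=\sum D(\gamma g)^s$ be the mirabolic Eisenstein series. For $s>1$,
\begin{equation}\label{eq:RS}
 \int_Y\abs\Phi^2E(\cdot,s)
 =C_n\frac{L(s,\pi\times\widetilde\pi)}{\zeta(ns)L_\pi}\int D^{s-1}\dd\nu.
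\end{equation}
By Li \cite[Theorem~2]{Li},
\begin{equation}\label{eq:Li}
 L_\pi\ll T^\eps,\qquad L(1+\eps,\pi\times\widetilde\pi)\ll T^\eps.
\end{equation}

Third, the average of $w$ over $[N,N]$ is
\begin{equation}\label{eq:abelian}
 \sum_{b\in(\Z\setminus\{0\})^r}
 \frac{A_\pi(\abs b)}{\delta(\abs b)^{1/2}}\,W_w(a(b)g),
\end{equation}
where the Hecke eigenvalues $A_\pi(b)$ are products of Schur polynomials in
the Satake parameters. The parameters at $p$ have product one and modulus
between $p^{-\vartheta}$ and $p^\vartheta$, where
$\vartheta=\frac12-\frac1{n^2+1}$ \cite{LRS}. Thus
$A_\pi(b)\ll\prod b_i^{\vartheta\min(i,n-i)+\eps}$. For $n\geq4$ we have
$i(n-i)/2-\vartheta\min(i,n-i)>1$ for every $i$, so
\begin{equation}\label{eq:summable}
 \sum_{b>0}\abs{A_\pi(b)}\,\delta(b)^{-1/2}\ll1.
\end{equation}

\subsection{Two bounds in the Kirillov model}

\begin{lemma}[Mean square]\label{lem:mean}
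Let $u$ be a fixed combination of words of length $j$. Then
\[
 L_\pi\int\frac1d\sum_i\abs{W_{uv_i}(a(y))}^2\frac D\delta\dd^\times y
 \ll T^{2j}.
\]
In case \textup{(C)} the bound is $T^{2j-1}$ if every word has a letter in
$\mathfrak p$. In particular,
\begin{equation}\label{eq:moments}
 \int\norm y^{2j}\dd\nu\ll T^{2j}.
\end{equation}
\end{lemma}

\begin{proof}
The words in question span a $K$-stable space. If $u_b$ is an orthonormal
basis of it, then $\sum_{b,i}\abs{W_{u_bv_i}}^2$ is right $K$-invariant.
Apply \eqref{eq:kirillov} and \eqref{eq:words}. For \eqref{eq:moments}, take
$u=E_{i,i+1}^j$ and use \eqref{eq:equivariance}.
\end{proof}

\begin{lemma}[Pointwise bound]\label{lem:sobolev}
For smooth $w\in\pi$, $0<\eta\leq1$ and an integer $A\geq0$,
\[
 L_\pi\abs{W_w(a(y))}^2\ll\eta^{-q}\frac{\delta(y)}{D(y)}
 (1+\eta^2\norm y)^{-2A}S_{q+A,\eta}(w)^2.
\]
In particular $L_\pi^{1/2}\abs{W_w(a(y))}\ll S_j(w)$ for some $j=j(n)$.
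\end{lemma}

\begin{proof}
By \eqref{eq:equivariance}, applied to $(\eta^2E_{i,i+1})^Aw$, we may assume
$A=0$. Let $Z_1,\dots,Z_q$ be a basis of the symmetric matrices of size
$n-1$, and put $g_t=\exp(t_1Z_1)\cdots\exp(t_qZ_q)$. Apply the Sobolev
inequality to $t\mapsto W_w(a(y)g_t)$ on a cube of side a small multiple of
$\eta$. On this cube,
\[
 (\eta\partial_t)^\beta W_w(a(y)g_t)=W_{uw}(a(y)g_t),\qquad
 u=\prod_i(\eta\Ad(h_i)Z_i)^{\beta_i},
\]
with $h_i=1+O(\eta)$. Each factor of $u$ is a bounded combination of the
letters $\eta X_a$ and $\eta^2Y_b$. The map $t\mapsto N_{n-1}a(y)g_t$ is
injective with Jacobian $\asymp D(y)/\delta(y)$, so \eqref{eq:kirillov}
gives the bound. The last assertion is the case $\eta=1$, since
$\delta/D\leq\norm y^{2c(n)}$.
\end{proof}

\section{The size of the Whittaker function}\label{s:W}

\begin{proposition}[Whittaker peak]\label{prop:W}
Let $n\geq2$. In case \textup{(C)},
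$L_\pi^{1/2}\norm W_\infty\asymp T^{c(n)+m/4}$. In case \textup{(M)},
\[
 T^{c(n)+m/6}\ll L_\pi^{1/2}\norm W_\infty\ll T^{c(n)+m/2}.
\]
\end{proposition}

\subsection{Cohomological type}

The sum $\sum_i\abs{W_{v_i}(g)}^2$ is the squared norm of the functional
$v\mapsto W_v(g)$ on $V$. It therefore equals $\abs{W_v(g)}^2$ for a single
unit vector $v\in V$. Lemma~\ref{lem:sobolev} with $\eta=T^{-1/2}$ and
\eqref{eq:dim} give
\[
 L_\pi\abs{W(a(y))}^2\ll\frac{T^{q/2}}d\,\norm y^{2c(n)}
 (1+\norm y/T)^{-2A}\ll T^{2c(n)+m/2}.
\]

For the lower bound we show that $\nu$ is concentrated on a thin set. Let
$B(y)$ be the antisymmetric tridiagonal matrix with
$B(y)_{i,i+1}=4\pi y_i$. Let $B_\ell$ be a real antisymmetric matrix whose
nonzero eigenvalues are the $\pm\ii\ell_j$. To a homogeneous polynomial $F$
of degree $j$ in the entries $\xi_{ik}$, $i<k$, of an antisymmetric matrix,
attach $u_F\in U(\mathfrak k_\C)$ by substituting $-\ii(E_{ik}-E_{ki})$ for
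$\xi_{ik}$ and symmetrizing. The $K$-average of $u_F$ is central, so the
Harish-Chandra isomorphism gives
\begin{equation}\label{eq:trace}
 \frac1d\tr(u_F|_V)=\int_KF(kB_\ell k^{-1})\dd k+O(T^{j-1}).
\end{equation}
On the other hand $E_{ik}-E_{ki}=2E_{ik}-(E_{ik}+E_{ki})$, and the bracket
lies in $\mathfrak p$. By \eqref{eq:equivariance},
\begin{equation}\label{eq:symbol}
 W_{u_Fv}(a(y))=F(B(y))\,W_v(a(y))+W_{u'v}(a(y)),
\end{equation}
where $u'$ is a combination of words of length $j$, each with a letter in
$\mathfrak p$. We make two choices of $F$.

First take $F=Q_j:=\tr\xi^{2j}$ with $1\leq j\leq m$. Then $u_F$ is a scalar
on $V$, given by \eqref{eq:trace}. Lemma~\ref{lem:mean} and
\eqref{eq:symbol} yield
\begin{equation}\label{eq:thin}
 \int\abs{Q_j(B(y))-Q_j(B_\ell)}^2\dd\nu\ll T^{4j-1}.
\end{equation}

Next take $F(\xi)=\det(e_n,\xi e_n,\dots,\xi^{n-1}e_n)^2$, of degree $2q$.
Then $F(B(y))$ is a positive constant times $D(y)^2$. The integral in
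\eqref{eq:trace} is $\gg T^{2q}$, because the eigenvalues of $B_\ell/T$ are
uniformly separated. Since $u_F$ commutes with $\mathrm O(n-1)$, the
function $\sum_iW_{u_Fv_i}\overline{W_{v_i}}$ is right
$\mathrm O(n-1)$-invariant. The polarized form of \eqref{eq:kirillov},
together with \eqref{eq:symbol} and Lemma~\ref{lem:mean}, gives
\[
 \int F(B(y))\dd\nu=\frac1d\tr(u_F|_V)+O(T^{2q-1/2})\gg T^{2q}.
\]
As $\int D^4\dd\nu\ll T^{4q}$ by \eqref{eq:moments}, the Paley--Zygmund
inequality shows that $D\gg T^q$ on a set of $\nu$-measure $\gg1$. Combine
this with \eqref{eq:moments}, \eqref{eq:thin} and Markov's inequality. For a
large constant $C$ we obtain $\nu(\mathcal B)\gg1$, where
\[
 \mathcal B=\big\{y\in[T/C,CT]^r:
 \abs{Q_j(B(y))-Q_j(B_\ell)}\leq CT^{2j-1/2}\ \ (1\leq j\leq m)\big\}.
\]

The functions $Q_j(B(y))$ have independent differentials on $\R_{>0}^r$.
Indeed, $B(y)$ is conjugate to $\ii J$, where $J$ is the Jacobi matrix with
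zero diagonal and off-diagonal entries $4\pi y_i$. A linear relation gives
an odd polynomial $p$ of degree less than $n$ with all $p(J)_{i,i+1}=0$. The
diagonal of $p(J)$ vanishes by parity. Hence $\tr(p(J)\dot J)=0$ for every
symmetric tridiagonal $\dot J$. The eigenvalues of a Jacobi matrix are
simple and form part of a coordinate system \cite{Mos}, so $p$ vanishes at
all $n$ of them, and $p=0$.

It follows that $\mathcal B$ has $\dd^\times y$-measure $O(T^{-m/2})$.
Therefore
\[
 1\ll\nu(\mathcal B)\ll L_\pi\norm W_\infty^2\,T^{-2c(n)-m/2},
\]
which proves Proposition~\ref{prop:W} in case (C).

\subsection{Localized vectors}

For the rest of this section we are in case (M), and $v$ is the unit
spherical vector. Write $\lambda=\ii T\mu$ and regard $\mu$ as a diagonal
matrix, with its entries in any order. Realize $\pi$ as the principal series
induced from $\ii T\mu$, acting on $L^2(M\bk K)$, where $M$ is the group of
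diagonal signs. Then $v=1$ and
\[
 (\pi(g)v)(k)=\ee^{(\rho+\ii T\mu)(H(kg))},
\]
where $g\in N\exp(H(g))K$ and $\mu(H)=\tr(\mu H)$.

The map $\xi(k)=k^{-1}\mu k$ identifies $M\bk K$ with the set $\mathcal O$
of symmetric matrices having the spectrum of $\mu$. Let $w_0$ be the long
Weyl element. For $x\in N$ let $k_x$ be the $K$-component of $w_0x$, and put
$\xi(x)=\xi(k_x)$. This is a diffeomorphism from $N$ onto the open set
$\mathcal O^\circ$ where all lower left minors of $k$ are nonzero. The set
$\mathcal O^\circ$ depends on the order of the entries of $\mu$. By Gaussian
elimination with pivoting, the $n!$ possible sets cover $\mathcal O$.

Let $\mathcal W$ be Jacquet's Whittaker function attached to $v$. Stade's
formula \cite{Sta} states that, for $s\geq1$,
\begin{equation}\label{eq:stade}
 \int\abs{\mathcal W(a(y))}^2\frac{D^s}\delta\dd^\times y
 =C_n(s)\prod_{i,j}
 \frac{\Gamma_\R(s+\lambda_i-\lambda_j)}{\Gamma_\R(1+\lambda_i-\lambda_j)}.
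\end{equation}
Take $s=1$ and compare with \eqref{eq:kirillov}. By uniqueness of Whittaker
functionals, \eqref{eq:W} is Jacquet's integral times a constant of size
$L_\pi^{-1/2}$. Thus, if $F$ is smooth and compactly supported in
$\mathcal O^\circ$,
\begin{equation}\label{eq:jacquet}
 L_\pi^{1/2}\abs{W_F(a(y))}\asymp\delta(y)^{1/2}
 \Big|\int_NF(k_x)\,\ee^{\rho(H(w_0x))}\,\ee^{\ii T\Theta(x)}\dd x\Big|,
\end{equation}
where
\[
 \Theta(x)=\mu(H(w_0x))-\sum_i\beta_ix_{i,i+1},\qquad\beta=2\pi y/T.
\]

To produce such vectors $F$, fix $\chi\in C_c^\infty(\mathfrak p)$ and write
$\chi(\zeta)=\int\check\chi(Z)\ee^{\ii\tr(\zeta Z)}\dd Z$. For
$\xi_0\in\mathfrak p$ and $T^{-1/3}\ll\tau\leq1$ put
\[
 v_\chi=\int_{\norm Z\leq T^{1/20}}\check\chi(Z)\,
 \ee^{-\ii\tr(\xi_0Z)/\tau}\,\pi\big(\exp(Z/T\tau)\big)v\dd Z.
\]
This vector does not depend on the order chosen for $\mu$, and
\begin{equation}\label{eq:L1}
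 \norm{W_{v_\chi}}_\infty\leq\norm{\check\chi}_1\norm W_\infty.
\end{equation}

\begin{lemma}[Localization]\label{lem:loc}
For any $j$ and $A$ we have $v_\chi=F+w$, where $S_j(w)\ll T^{-A}$ and
\[
 F(k)=\sum_\gamma p_\gamma(k)\,
 (\partial^\gamma\chi)\Big(\frac{\xi(k)-\xi_0}\tau\Big).
\]
The sum is over boundedly many multi-indices, $p_0=1$, and for $\gamma\ne0$
the function $p_\gamma$ and all its derivatives are $O(T^{-1/6})$.
\end{lemma}

\begin{proof}
For $Z\in\mathfrak p$, the linear term of $H(k\exp Z)$ is the diagonal part
of $kZk^{-1}$. Hence
\[
 (\rho+\ii T\mu)\big(H(k\exp(Z/T\tau))\big)=\ii\tr(\xi(k)Z)/\tau+R(k,Z).
\]
The Taylor coefficients of $R$ in $Z$ of degree $l\geq1$ are
$O((T\tau^2)^{-l/2})=O(T^{-l/6})$, as are their derivatives in $k$. The same
is then true of $\ee^R$. Expand $\ee^R$ to high order. On
$\norm Z\leq T^{1/20}$ the remainder is smaller than any prescribed power of
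$T^{-1}$. In the remaining terms remove the cutoff, using the rapid decay of
$\check\chi$, and apply Fourier inversion. Finally,
$S_j(w)\ll T^j\norm w_{C^j(K)}$.
\end{proof}

By Lemma~\ref{lem:sobolev}, $w$ contributes $O(L_\pi^{-1/2}T^{-A})$ to the
Whittaker function.

\subsection{The phase and its Hessian}

Differentiating along the left-invariant vector fields of $N$ gives
\[
 E_{ij}\Theta=\xi(x)_{ij}-\beta_i\mathbf 1_{j=i+1}\qquad(i<j).
\]
So $x$ is critical exactly when $\xi(x)$ is tridiagonal with off-diagonal
entries $\beta_i$, as found in \cite{BT}. There is a Jacobi matrix
$J_0\in\mathcal O$ with positive off-diagonal entries which is symmetric
about both diagonals, and it depends continuously on $\mu$ \cite{dBG}.

\begin{lemma}[Corank]\label{lem:corank}
For $\beta\in\R_{\geq0}^r$, the Hessian of $\Theta$ has corank at most $m$
at every critical point. The matrix $J_0$ lies in $\mathcal O^\circ$, and
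there the corank is exactly $m$.
\end{lemma}

\begin{proof}
Let $J=\xi(x)$ be critical. The kernel of the Hessian is identified with the
space of diagonal matrices tangent to $\mathcal O$ at $J$. Since $J$ has
simple spectrum, a symmetric $Z$ is tangent exactly when $\tr(Zp(J))=0$ for
all polynomials $p$. Thus the corank is $n-\dim\mathcal D$, where
$\mathcal D$ is the space of diagonals of the matrices $p(J)$.

Suppose first that all $\beta_i>0$. The eigenvector with eigenvalue $z$ is
proportional to $(P_0(z),\dots,P_{n-1}(z))$, where $P_i$ is a polynomial of
degree exactly $i$. So $\dim\mathcal D$ is the rank of the matrix
$(P_i(\mu_j)^2)$. The polynomials $P_i^2$ with $2i\leq n-1$ are linearly
independent on any $n$ points, whence $\dim\mathcal D\geq\lceil n/2\rceil$.
If some $\beta_i$ vanish, then $J$ splits into blocks with disjoint spectra,
and the same bound follows by adding over the blocks.

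If $J_0=\xi(k)$, the rows of $k$ are the eigenvectors of $J_0$. Its lower
left minors are therefore nonzero multiples of Vandermonde determinants, and
$J_0\in\mathcal O^\circ$. Each $p(J_0)$ is symmetric about both diagonals,
so its diagonal is a palindrome. Hence $\dim\mathcal D\leq\lceil n/2\rceil$.
\end{proof}

\subsection{Conclusion}

All estimates below are uniform in $\mu$, which ranges over a compact set of
regular vectors.

For the upper bound take $\tau=1$ and $\xi_0=0$. Choose finitely many
$\chi_i$ whose sum is $1$ near $\mathcal O$, each supported so that it meets
$\mathcal O$ in a compact subset of one of the sets $\mathcal O^\circ$. By
Lemma~\ref{lem:loc}, $v=\sum v_{\chi_i}$ up to a negligible vector. Apply
\eqref{eq:jacquet} to each piece, with the corresponding order of $\mu$. For
bounded $\beta$, Lemma~\ref{lem:corank} allows stationary phase in $q-m$
variables near every critical point, so the integral is $O(T^{-(q-m)/2})$.
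For large $\beta$, integration by parts gives $O((T\norm\beta)^{-A})$. Since
$\delta(y)^{1/2}\ll T^{c(n)+q/2}\norm\beta^{c(n)+q/2}$, we obtain
$L_\pi^{1/2}\norm W_\infty\ll T^{c(n)+m/2}$.

For the lower bound take $\xi_0=J_0=\xi(x_0)$, and let $\beta$ be the
off-diagonal of $J_0$. Then $y_i\asymp T$. Take $\chi\geq0$ with
$\chi(0)=1$, and $\tau=\theta T^{-1/3}$ for a small constant $\theta$. In
\eqref{eq:jacquet} substitute $x=x_0\exp(\tau z)$ with $z=(z',z'')$, where
$z''\in\R^m$ runs over the kernel of the Hessian. The variable $z$ is
bounded, and
\[
 T\Theta(x)=T\Theta(x_0)+T\tau^2Q(z')+R_1(z).
\]
Here $Q$ is a nondegenerate quadratic form in $q-m$ variables, and $R_1$ and
all its derivatives are $O(T\tau^3)=O(\theta^3)$. Absorb $\ee^{\ii R_1}$
into the amplitude and apply stationary phase in $z'$, with large parameter
$T\tau^2$. The integral has size
\[
 \tau^q(T\tau^2)^{-(q-m)/2}\,
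 \Big|\int\chi\big(d\xi_{x_0}(0,z'')\big)\dd z''
 +O(\theta^3)+O_\theta(T^{-1/6})\Big|.
\]
For small fixed $\theta$ this is $\gg T^{-q/2+m/6}$. Multiplying by
$\delta(y)^{1/2}\asymp T^{c(n)+q/2}$ and using \eqref{eq:L1} completes the
proof of Proposition~\ref{prop:W}.

\section{The automorphic form in the cusp}\label{s:cusp}

\begin{proposition}[Reduction to the first coefficient]\label{prop:reduction}
We have
\[
 \norm\Phi_\infty\ll\norm W_\infty+T^{c(n)+e+\eps}L_\pi^{-1/2},
\]
with $e=3/2$ in case \textup{(M)} for $n\geq6$, and $e=1/3$ in case
\textup{(C)} for $n\geq4$.
\end{proposition}

\subsection{The local bound and the mass}

Let $\mathcal M(g)$ be the integral of $\abs\Phi^2$ over the unit ball in
$Y$ about the image of $g$.

\begin{lemma}[Local bound]\label{lem:local}
If $g=xa(y)$ is reduced, then
\[
 \abs{\Phi(g)}^2\ll T^{\sigma r}\prod_\alpha(T^\sigma+y^\alpha)\,
 \mathcal M(g).
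\]
\end{lemma}

\begin{proof}
On $V$ the operator $\Delta$ is a scalar $-E$ with $E\ll T^{2\sigma}$. Hence
\[
 \Delta\abs\Phi^2=-2E\abs\Phi^2+\frac2d\sum_{a,i}\abs{X_av_i}^2
 \geq-2E\abs\Phi^2
\]
on $X$. Put $\eta=T^{-\sigma}$. After rescaling, the mean value inequality
for subsolutions \cite[Theorem~9.20]{GT} gives
\[
 \abs{\Phi(g)}^2\ll\eta^{-(q+r)}\int_{B_X(gK,\eta)}\abs\Phi^2.
\]
Lemma~\ref{lem:count} bounds the multiplicity with which this ball covers
its image in $Y$.
\end{proof}

\begin{lemma}[Mass in the cusp]\label{lem:mass}
If $g=xa(y)$ is reduced, then
\[
 \mathcal M(g)\ll\frac{T^\eps}{L_\pi\max(D(y),D^*(y))}.
\]
\end{lemma}

\begin{proof}
Let $s=1+\eps$. On the unit ball about $g$ we have
$E(\cdot,s)\gg D(y)^s\gg D(y)$. By \eqref{eq:moments} and Jensen's
inequality, $\int D^\eps\dd\nu\ll T^{q\eps}$. Now \eqref{eq:RS} and
\eqref{eq:Li} give the bound with $D$, after renaming $\eps$. The
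automorphism $g\mapsto w_0\,{}^tg^{-1}w_0$ preserves $\Gamma$, $K$ and $N$
and reverses the order of the $y_i$. It replaces $\pi$ by $\widetilde\pi$,
which has the same $T$ and $L_\pi$. This gives the bound with $D^*$.
\end{proof}

\subsection{Unipotent averages}

Let $\mathcal R$ be a set of positive roots whose root groups generate a
normal subgroup $N_{\mathcal R}$ of $N$ with no other roots. Write
$w^{\mathcal R}(g)$ for the average of $w(xg)$ over
$x\in(\Gamma\cap N_{\mathcal R})\bk N_{\mathcal R}$. The next lemma is a
uniform version of the classical argument for the rapid decay of cusp forms
\cite{HC}.

\begin{lemma}[Averaging]\label{lem:average}
If $v\in V$ is a unit vector and $g=xa(y)$ is reduced, then
\[
 \abs{v(g)-v^{\mathcal R}(g)}\ll T^{n^2}\delta(y)^{1/2}
 \Big(\frac T{\min_{\alpha\in\mathcal R}y^\alpha}\Big)^A.
\]
\end{lemma}

\begin{proof}
The Sobolev inequality on $G$ and Lemma~\ref{lem:count} with $\eta=1$ give
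$\abs{w(xa(y))}\ll\delta(y)^{1/2}S_{n^2}(w)$ for every $x\in N$. Let
$\alpha$ have least height in $\mathcal R$, and put
$\mathcal R'=\mathcal R\setminus\{\alpha\}$. The root group of $\alpha$ is
central in $N/N_{\mathcal R'}$, so
\[
 v^{\mathcal R'}(\exp(tE_\alpha)g)=v^{\mathcal R'}(g\exp(tE_\alpha/y^\alpha)).
\]
This function of $t$ has period one and mean $v^{\mathcal R}(g)$. Its $A$th
derivative is at most a constant times
$(y^\alpha)^{-A}\delta(y)^{1/2}S_{n^2}(E_\alpha^Av)$, and
$S_{n^2}(E_\alpha^Av)\ll T^{n^2+A}$. This bounds
$v^{\mathcal R'}(g)-v^{\mathcal R}(g)$. Repeat until no roots remain.
\end{proof}

\subsection{The three regions}

We prove Proposition~\ref{prop:reduction}. Let $g=xa(y)$ be reduced. Since
$\norm\Phi_\infty\geq1$, errors $O(T^{-1})$ may be ignored.

\paragraph{Above the turning height.}
Suppose that the largest coordinate $y_i$ exceeds $T^{1+\eps}$. Let
$N_{\mathcal R}$ be the unipotent radical of the $i$th maximal parabolic.
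Then $v^{\mathcal R}=0$ by cuspidality, and $y^\alpha\gg y_i$ on
$\mathcal R$. Lemma~\ref{lem:average} with $A$ large gives
$\abs{\Phi(g)}\ll T^{-1}$. From now on all $y_i\leq T^{1+\eps}$.

\paragraph{The abelian region.}
Suppose that $y_jy_{j+1}\geq T^{1+\eps}$ for every $j$. Let $\mathcal R$
consist of the nonsimple roots. By Lemma~\ref{lem:average}, each $v_i(g)$
equals the series \eqref{eq:abelian} up to $O(T^{-1})$. Minkowski's
inequality and \eqref{eq:summable} give
$\abs{\Phi(g)}\ll\norm W_\infty+T^{-1}$.

\paragraph{The remaining region.}
Now $y_jy_{j+1}\leq T^{1+\eps}$ for some $j$. Passing to $\widetilde\pi$ if
necessary, we may assume that $j\leq(n-1)/2$. Write
$y_i\asymp T^{1-t_i+O(\eps)}$, with $t$ in the polytope
\[
 \Pi=\{t\in[0,1]^r:t_j+t_{j+1}\geq1\},
\]
and let $\alpha(t)=t_i+\dots+t_{k-1}$ for $\alpha=(i,k)$. We have
$\sum_\alpha\hgt\alpha=2c(n)+q$. Lemmas~\ref{lem:local} and \ref{lem:mass}
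therefore give $L_\pi\abs{\Phi(g)}^2\ll T^{2c(n)+f(t)+O(\eps)}$, where
\[
 f(t)=\sigma r-\sum_\alpha\min(\hgt\alpha-\sigma,\alpha(t))+\sum_ii\,t_i.
\]
We must show that $f\leq2e$ on $\Pi$.

The function $f$ is convex, so it suffices to test the vertices of $\Pi$.
These are the indicator vectors of the sets $S\subset\{1,\dots,r\}$ which
meet $\{j,j+1\}$. Let $q_S$ be the number of intervals of integers contained
in $S$. At such a vertex the minimum equals $\alpha(t)-\sigma$ for the $q_S$
roots supported in $S$, and $\alpha(t)$ for all others. Hence
\begin{equation}\label{eq:vertex}
 f(\mathbf 1_S)=\sigma(n-1+q_S)-\sum_{i\in S}\omega_i,\qquad
 \omega_i=i(n-1-i).
\end{equation}
Let $n\geq5$ and let $s$ be the number of elements of $S$ other than $n-1$.
Then $s\geq1$, because $j+1\leq n-2$. Since $\omega_i\geq n-2$ for
$i\leq n-2$,
\begin{equation}\label{eq:s}
 f(\mathbf 1_S)\leq\sigma\Big(n-1+\binom{s+2}2\Big)-s(n-2),
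\end{equation}
and the right side is convex in $s$.

In case (C) with $n\geq5$, the right side of \eqref{eq:s} is
$3-n/2\leq1/2$ at $s=1$ and is negative at $s=n-2$. So $f\leq1/2$.

In case (M) with $n\geq6$, it is $9-n\leq3$ at $s=2$, and
$q-(n-2)(n-3)\leq3$ at $s=n-3$. If $s=n-2$, then \eqref{eq:vertex} gives
$f\leq n-1+q-2c(n)\leq0$. If $s=1$, then $S\subset\{i,n-1\}$ with
$i\leq j+1\leq n-3$. Then $q_S\leq2$, and \eqref{eq:vertex} gives $f\leq3$.

In case (C) with $n=4$ we have $j=1$. Here we bound $\max(D,D^*)$ below by
$D^{2/3}(D^*)^{1/3}$ instead of by $D$. This replaces $\omega$ in
\eqref{eq:vertex} by $(4/3,2,2/3)$, and the values at the vertices are
\[
\begin{array}{c|cccccc}
 S&\{1\}&\{2\}&\{1,2\}&\{1,3\}&\{2,3\}&\{1,2,3\}\\\hline
 f&2/3&0&-1/3&1/2&1/3&1/2
\end{array}
\]
So $f\leq2/3$. This proves Proposition~\ref{prop:reduction}.

\section{Proof of the theorems}\label{s:proof}

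\subsection{Individual forms}

Recall that $\norm W_\infty\leq\norm\Phi_\infty$. In case (M), the lower
bound in \eqref{eq:M} follows from Proposition~\ref{prop:W}. The upper bound
follows from Propositions~\ref{prop:W} and \ref{prop:reduction}, since
$m/2\geq3/2$ for $n\geq6$. If $n\geq20$, then $m/6>3/2$. The error term in
Proposition~\ref{prop:reduction} is then smaller than $\norm W_\infty$,
which gives \eqref{eq:equiv}. This proves Theorem~\ref{thm:M}.

In case (C) we have $m/4\geq1/2>1/3$, and the same two propositions give
\eqref{eq:C}. By Newton--Thorne \cite{NT}, $\Sym^{n-1}f$ is cuspidal of
level one. It is of type (C) with $\ell_j=(n+1-2j)(k-1)+1$, so it is
uniformly regular and $T\asymp k$. Moreover
\[
 L_\pi=\prod_{j=1}^{n-1}L(1,\Sym^{2j}f).
\]
Each factor is bounded below by a negative power of $\log k$, because these
$L$-functions have no exceptional zeros \cite{Zha}. With \eqref{eq:Li} this
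gives $L_\pi=k^{o(1)}$, and proves Theorem~\ref{thm:C}.

\subsection{Almost all Maass forms}

Let $\mathcal F$ be the family in Corollary~\ref{cor}. By the Weyl law
\cite{MT}, $\#\mathcal F\gg T_0^{q+r}$. In view of \eqref{eq:M},
\eqref{eq:Li} and Markov's inequality, it is enough to prove
\begin{equation}\label{eq:avg}
 \sum_{\pi\in\mathcal F}L_\pi^{-1}\ll T_0^{q+r}.
\end{equation}
Stirling's formula in \eqref{eq:stade} gives $\int D^j\dd\nu\asymp T^{qj}$
for $j=1,2$. By the Paley--Zygmund inequality and \eqref{eq:moments}, there
is a fixed box $\mathcal B_0=[T_0/C,CT_0]^r$ with $\nu(\mathcal B_0)\gg1$.
Hence
\[
 L_\pi^{-1}\ll T_0^q\int_{\mathcal B_0}\int_{\Gamma_N\bk N}
 \abs{\phi(xa(y))}^2\dd x\,\frac{\dd^\times y}{\delta(y)}.
\]
The sum $\sum_{\mathcal F}\abs{\phi(g)}^2$ is the maximum of $\abs{F(g)}^2$
over unit vectors $F$ in the span of the forms $\phi$. Such $F$ satisfy
$\norm{\Delta^jF}\ll T_0^{2j}$. The interior elliptic estimate on a ball of
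radius $1/T_0$ and Lemma~\ref{lem:count} give, for $y\in\mathcal B_0$,
\[
 \abs{F(g)}^2\ll T_0^{q+r}\prod_\alpha(1+y^\alpha/T_0)\ll T_0^r\delta(y).
\]
Summing over $\mathcal F$ proves \eqref{eq:avg} and the corollary.

\subsection{Why the proof stops short of an exact Maass exponent}

For $n\geq20$, the gap between $m/6$ and $m/2$ in \eqref{eq:M} is a question
about the oscillatory integral \eqref{eq:jacquet} alone. Our upper bound
uses no cancellation along the kernel of the Hessian. Closing the gap would
require uniform control of the higher terms of $\Theta$ at every critical
point, which we do not have. The point $J_0$ need not give the largest
value: for $n=3$ and self-dual parameters, the Pearcey singularities of
\cite{BT} contribute $T^{1/4}$ instead of $T^{1/6}$.

We have not proved \eqref{eq:equiv} for $n<20$ or \eqref{eq:C} for $n=3$. In
those cases our bound outside the abelian region is too weak. Finally, the
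factor $L_\pi^{-1/2}$ is part of the answer. By \eqref{eq:C}, the bound
$\norm\Phi_\infty\ll T^{c(n)+m/4+\eps}$ for all $\eps>0$ and all uniformly
regular $\pi$ of type (C) is equivalent to $L_\pi\gg T^{-\eps}$ for the same
family.

\end{document}
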